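\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\bil}[2]{\langle #1,#2\rangle}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{defi}[prop]{\bf Definition}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{theo}{\bf Theorem}

\begin{document}
\title[The $c_2$ completion conjecture]{Cutting regular graphs open and the
completion conjecture for the $c_2$ invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

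\begin{abstract}
We prove the completion conjecture of Brown and Schnetz: the $c_2$ invariant
of the graph obtained by deleting a vertex from a connected $4$-regular graph
does not depend on the vertex. This was known over prime fields. Our proof
works over every finite field, and even in the Grothendieck ring of varieties
over $\ZZ$. We also obtain $c_2$ by renormalizing an evaluation of the closed
graph which vanishes modulo $q^6$, and we deduce that $c_2$ is invariant under
twists for every prime power $q$.
\end{abstract}

\maketitle

\section*{Introduction}

Much of what is known about the arithmetic of Feynman integrals comes from
counting points over finite fields. To a graph $H$ one attaches the polynomials
$$\Psi_H=\sum_{T}\prod_{e\notin T}x_e,\qquad \Phi_H=\sum_T\prod_{e\in T}x_e,$$
where $T$ runs over the spanning trees of $H$. Let $X_H$ be the affine scheme
$\Psi_H=0$. If $H$ has at least three vertices, then $q^2$ divides
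$\#X_H(\FF_q)$, and the \emph{$c_2$ invariant} \cite{S11,BS} is
$$c_2(H)_q=\#X_H(\FF_q)/q^2 \pmod q .$$
The graphs of interest in $\phi^4$ theory are the graphs $G\setminus v$, where
$G$ is a connected $4$-regular graph and $v$ is a vertex. Throughout, $G$ is
simple, as is every completed primitive graph with at least five vertices.
When the Feynman period of $G\setminus v$ converges, it is independent of $v$,
by conformal symmetry \cite{S10}. Brown and Schnetz conjectured that
$c_2(G\setminus v)_q$ is independent of $v$ for every prime power $q$
\cite[Conjecture 4]{BS}. Yeats \cite{Y} and Hu and Yeats \cite{HY} proved this
for $q=2$. Panzer and Yeats \cite{PY} proved it whenever $q$ is prime. These
proofs identify $c_2$ with a coefficient of a polynomial, by the
Chevalley--Warning argument. For $q=p^s$ that argument gives information only
modulo $p$ (see \cite{EY}). We know of no earlier proof for $q$ not prime.

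Our view of $c_2$ as a renormalization is borrowed from the work of Geer and Patureau-Mirand on quantum
link invariants \cite{GP}. Their invariant vanishes on closed links, so they
cut one strand open and renormalize. To see that the choice of strand does not
matter, they cut two strands at once and compare the two ways of closing one
of them, with the help of an auxiliary strand. Our argument with vertices is similar.
Cutting two adjacent vertices $v,w$ out of $G$ leaves a graph $K$. We attach to
$K$ an open subset of a Grassmannian which is symmetric in $v$ and $w$, and we
recover either of the two $c_2$ invariants by summing over an auxiliary line.
No quantum groups are needed.

Let $K_0(\Var_\ZZ)$ be the Grothendieck ring of schemes of finite type over
$\ZZ$, and let $\LL$ be the class of the affine line.

\begin{theo}\label{T:completion}
Let $G$ be a connected simple $4$-regular graph and let $v,w$ be vertices of
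$G$. Then
$$[X_{G\setminus v}]\equiv[X_{G\setminus w}]\pmod{\LL^3}
\quad\text{in }K_0(\Var_\ZZ).$$
In particular, $c_2(G\setminus v)_q=c_2(G\setminus w)_q$ for every prime
power $q$.
\end{theo}

Theorem \ref{T:completion} is proved in Section \ref{S:completion}. On the way
we show that $\Psi_H$ and $\Phi_H$ have the same $c_2$ invariant for every graph
with $n\geq4$ vertices and $2n-2$ edges (Proposition \ref{P:dual}). For point
counts, Doryn \cite{D} proved this for a class of graphs containing the planar
ones.

In Section \ref{S:closed} we identify the evaluation of closed graphs which
$c_2$ renormalizes. Let $\VV=\FF_q^3\oplus\FF_q^3$, with the quadratic form
$Q(A,B)=A\cdot B$ and its polar form $\bil{\ }{\ }$. A vector $X$ is
\emph{null} if $Q(X)=0$. For a simple graph $\Gamma$, let $Z(\Gamma)$ be the
number of ways to color the vertices by null vectors so that adjacent vertices
receive orthogonal colors.

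\begin{theo}\label{T:closed}
Let $G$ be a simple $4$-regular graph with $\nu$ vertices. For every prime
power $q$ and every vertex $v$,
$$Z(G)\equiv(-1)^{\nu+1}\,q^6\,c_2(G\setminus v)_q\pmod{q^7}.$$
\end{theo}

Section \ref{S:twist} applies Theorem \ref{T:closed} to another symmetry of
periods found by Schnetz \cite{S10}. Suppose that $G$ is the union of two
edge-disjoint subgraphs $G_1,G_2$ which share exactly four vertices $1,2,3,4$.
Let $d_i$ be the degree of $i$ in $G_1$, and suppose that $d_1=d_2$ and
$d_3=d_4$. Regluing $G_1$ to $G_2$ along the permutation $\sigma=(12)(34)$ gives
a $4$-regular graph $G'$, called a \emph{twist} of $G$.

\begin{theo}\label{T:twist}
Let $G$ and $G'$ be simple $4$-regular graphs related by a twist. Then
$c_2(G\setminus v)_q=c_2(G'\setminus v')_q$ for every prime power $q$ and all
vertices $v$ of $G$ and $v'$ of $G'$.
\end{theo}

For $q$ prime, Theorem \ref{T:twist} is due to Panzer and Yeats \cite{PY}. We
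prove it only for point counts, and not in the Grothendieck ring. The broader
conjecture of \cite{BS}, that equal periods force equal $c_2$ invariants, is
not addressed here.

Several ingredients come from elsewhere. Yeats \cite{Y} already compares two
decompletions by deleting two adjacent vertices, and Brown and Schnetz
\cite{BS} compute $c_2$ by eliminating a trivalent vertex. Belkale and Brosnan
\cite{BB} relate graph hypersurfaces to incidence schemes of vectors and
symmetric matrices. Stresses, motions and their projective invariance are
classical in rigidity theory (see \cite{WW}). The space $\VV$ is the finite
field version of the embedding space of four-dimensional conformal geometry.
Descriptions of $c_2$ by quadrics in momentum and position space appear in
\cite{BSY,D}.

\section{Preliminaries}

We fix our conventions for counting and prove the facts about symmetric
determinants that are used later.

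\subsection{Counting in the Grothendieck ring}
In this section and the next we write $q$ for $\LL$, and $\#C$ for the class of
a constructible set $C$. A reader interested only in point counts can take
$\FF=\FF_q$ and read every formula literally.

Let $S$ be a scheme of finite type over $\ZZ$ or over a field. By a function on
$S$ we mean an element $\varphi$ of $K_0(\Var_S)$. Its value $\varphi(s)$ at a
point $s$ is its pullback to the residue field of $s$, and
$\sum_{s\in S}\varphi(s)$ is its pushforward to the base. We write
$\chi(\cdots)$ for the characteristic function of a constructible condition.

\begin{lem}\label{L:points}
If $\varphi(s)\equiv0\pmod{q^j}$ for every point $s$ of $S$, then
$\sum_s\varphi(s)\equiv0\pmod{q^j}$.
\end{lem}
\begin{proof}
The Grothendieck ring of the residue field of a generic point is the direct
limit of the rings $K_0(\Var_U)$ over its open neighborhoods $U$
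(see \cite{NS}). So the congruence holds over a nonempty open set. Noetherian
induction on the complement completes the proof.
\end{proof}

Thus congruences may be checked fiber by fiber, over an arbitrary field $\FF$.
We do this without further comment. We often use that a vector space $E$
satisfies
\begin{equation}\label{E:zero}
\#E=q^{\dim E}\equiv\chi(E=0)\pmod q .
\end{equation}

\subsection{Symmetric determinants}
For a polynomial $f$ in $N$ variables, put $U(f)=\#\{x\in\Aff^N:f(x)\neq0\}$.

\begin{lem}\label{L:det}
Let $M(x)$ be a symmetric $k\times k$ matrix of linear forms in $N\geq k+3$
variables. For a subspace $P\subset\FF^k$, put $S(P)=\{x:M(x)P=0\}$.
\begin{enumerate}
\item If $N>2k$, then $U(\det M)\equiv0\pmod{q^3}$.
\item If $N=2k$, then
$U(\det M)\equiv q^2\,\#\{P\in\Gr(2,k):\dim S(P)=1\}\pmod{q^3}$.
\end{enumerate}
\end{lem}
\begin{proof}
The $q$-binomial theorem gives
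$\sum_j(-1)^jq^{j(j-1)/2}\,\#\Gr(j,c)=\chi(c=0)$. Apply this to the kernel of
$M(x)$ and sum over $x$:
$$U(\det M)=\sum_j(-1)^jq^{j(j-1)/2}\sum_{P\in\Gr(j,k)}q^{\dim S(P)}.$$
The terms with $j\geq3$ are divisible by $q^3$. So are those with $j\leq1$,
since for them $\dim S(P)\geq N-k\geq3$. For $j=2$, the symmetry of $M$ shows
that $M(x)P=0$ imposes at most $2k-1$ conditions. Hence
$\dim S(P)\geq N-2k+1$, and both statements follow.
\end{proof}

Let $H$ be a connected graph with $n$ vertices and first Betti number $h$. By
the matrix-tree theorem, $\Phi_H$ is the determinant of the weighted Laplacian
acting on functions on the vertices modulo constants, a symmetric matrix of
size $n-1$. Dually, $\Psi_H$ is the determinant of the form
$\sum_ex_e\,c_ec'_e$ on cycles $c,c'\in H_1(H;\ZZ)$, of size $h$. Both
polynomials have degree at most one in each variable. We homogenize them to
multilinear forms on a product of projective lines.

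\begin{prop}\label{P:dual}
Let $H$ be a graph with $n\geq4$ vertices and $N=2n-2$ edges, and let $f$ be
$\Psi_H$ or $\Phi_H$. If any of the variables are allowed to range over $\PP^1$
instead of $\Aff^1$, the class of the locus $f\neq0$ does not change modulo
$q^3$. Moreover,
$$[X_H]\equiv-U(\Psi_H)\equiv-U(\Phi_H)\pmod{q^3}.$$
\end{prop}
\begin{proof}
If $H$ is disconnected, both polynomials vanish. Otherwise $h=n-1$. Consider
the stratum where $x_e=\infty$ exactly for the edges $e$ in a nonempty set $J$.
There $f$ becomes the coefficient of $\prod_{e\in J}x_e$, which is $0$ or
$\Psi_{H\setminus J}$ or $\Phi_{H/J}$. If it is nonzero, it is a symmetric
determinant of size $h-|J|$ in $2h-|J|$ variables. By Lemma \ref{L:det}(1) the
stratum contributes $0$ modulo $q^3$. This proves the first statement. The
involution $x_e\mapsto1/x_e$ of $(\PP^1)^N$ exchanges the two homogenized
polynomials, so $U(\Psi_H)\equiv U(\Phi_H)$. Finally,
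$[X_H]=q^N-U(\Psi_H)$.
\end{proof}

\subsection{Stresses}
Let $\Gamma$ be a simple graph with vertex set $V$. Let $\M_\Gamma$ be the space
of symmetric $V\times V$ matrices $M$ such that $M_{uu'}=0$ whenever $u$ and
$u'$ are distinct and not adjacent. The \emph{stresses} of a subspace
$P\subset\FF^V$ are the elements of
$$\Str_\Gamma(P)=\{M\in\M_\Gamma:MP=0\}.$$
We use two immediate facts. First, the matrices in $\M_\Gamma$ which kill the
constant function $\one$ are exactly the weighted Laplacians of $\Gamma$.
Second, $\dim\Str_\Gamma(P)$ is unchanged when $P$ is multiplied by an
invertible diagonal matrix.

The next lemma will dispose of all boundary terms. Let $u$ be a vertex and let
$\Pi\subset\FF^V$ be a plane of functions vanishing at $u$. Put
$E=\FF^{V\setminus u}/\Pi$. For $x\in E$, let $P_x$ be spanned by $\Pi$ and by a
lift of $x$, extended by the value $1$ at $u$. As $x$ runs over $E$, the space
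$P_x$ runs once over the three-dimensional spaces which contain $\Pi$ and do
not vanish at $u$.

\begin{lem}\label{L:boundary}
Suppose that $u$ has degree $d$, and let $E'\subset E$ be a linear subspace of
codimension at most $c$, where $c\leq d-2$. Then
$$\sum_{x\in E'}q^{\dim\Str_\Gamma(P_x)}\equiv0\pmod{q^{\,d-2-c}}.$$
\end{lem}
\begin{proof}
Write $M\in\M_\Gamma$ in blocks: a matrix $M'\in\M_{\Gamma\setminus u}$, a
column $\beta$ supported on the neighbors of $u$, and the diagonal entry $\mu$.
Then $MP_x=0$ if and only if
$$M'\Pi=0,\qquad\beta\perp\Pi,\qquad\beta=-M'x,\qquad\mu=-\beta\cdot x.$$
Fix $M'$ with $M'\Pi=0$. It induces a linear map $E\to E^*=\Pi^\perp$. Let
$\mathcal B\subset E^*$ consist of the vectors supported on the neighbors of
$u$, so that $\dim\mathcal B\geq d-2$. The solutions $(x,\beta,\mu)$ with
$x\in E'$ correspond to the $x\in E'$ with $M'x\in\mathcal B$. Since
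$\dim E=\dim E^*$, these $x$ form a vector space of dimension at least $d-2-c$.
Now sum over $M'$.
\end{proof}

\section{Proof of Theorem \ref{T:completion}}\label{S:completion}

Since $G$ is connected, we may assume that $v$ and $w$ are adjacent. In this
section we express $X_{G\setminus v}$ through the graph $K=G\setminus\{v,w\}$,
and then show that the expression is symmetric in $v$ and $w$.

Let $V$ be the vertex set of $K$ and let $m=|V|\geq3$. Then $K$ has $2m-3$
edges. Let $T_v\subset V$ and $T_w\subset V$ be the sets of the three remaining
neighbors of $v$ and of $w$. They may overlap. A vertex $u$ has degree
$4-\chi(u\in T_v)-\chi(u\in T_w)$ in $K$.

\begin{defi}
A three-dimensional subspace $P\subset\FF^V$ is \emph{free} if $\Str_K(P)=0$.
For a set $T$ of three vertices, $P$ is \emph{$T$-transversal} if the
restriction $P\to\FF^T$ is bijective. For nonzero $y\in\FF^V$ we put
\begin{align*}
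\kappa_T(y)&=\#\{P: y\in P,\ P\text{ is free and $T$-transversal}\},\\
I&=\#\{P: P\text{ is free, $T_v$-transversal and $T_w$-transversal}\}.
\end{align*}
\end{defi}

We first close the cut at $w$. This needs a small computation.

\begin{lem}\label{L:lagr}
Let $\Lambda\subset\FF^2\oplus\FF^2\oplus\FF^2$ be Lagrangian for the sum of the
three determinant forms. Let $\varepsilon_i\in\{0,1\}$ be the dimension of its
intersection with the $i$-th summand. The triples of lines
$(\ell_1,\ell_2,\ell_3)\in(\PP^1)^3$ with
$\Lambda\cap(\ell_1\oplus\ell_2\oplus\ell_3)=0$ have class
$$q^3+q^2(2-\varepsilon_1-\varepsilon_2-\varepsilon_3
+\varepsilon_2\varepsilon_3).$$
\end{lem}
\begin{proof}
If every $\varepsilon_i$ is $1$, then $\Lambda$ is a sum of three lines and the
class is $q^3$. Otherwise we renumber so that $\varepsilon_3=0$. It suffices to
show that $\varepsilon_1+\varepsilon_2\leq1$ and that the class is
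$q^3+q^2(2-\varepsilon_1-\varepsilon_2)$.

Since $\varepsilon_3=0$, the Lagrangian $\Lambda$ projects onto the third
summand. The kernel of this projection is a line, spanned by some
$(a_1,a_2,0)$. Hence $\varepsilon_1+\varepsilon_2$ is $1$ if one of $a_1,a_2$ is
zero, and $0$ otherwise. Call $(\ell_1,\ell_2)$ bad if $a_1\in\ell_1$ and
$a_2\in\ell_2$. For a bad pair no $\ell_3$ works. For any other pair, the nonzero
space $\Lambda\cap(\ell_1\oplus\ell_2\oplus\FF^2)$ injects into the third summand
with isotropic image. This image is a line, and every $\ell_3$ different from
it works. The bad pairs have class $1$ if $\varepsilon_1+\varepsilon_2=0$, and
$q+1$ otherwise. So the class is $q((q+1)^2-1)$ or $q((q+1)^2-(q+1))$, as
required.
\end{proof}

\begin{prop}\label{P:cut}
We have $[X_{G\setminus v}]\equiv-q^2\,\kappa_{T_w}(\one)\pmod{q^3}$.
\end{prop}
\begin{proof}
Write $T=T_w=\{1,2,3\}$ and $H=G\setminus v$. Let $\alpha$ be the edge variables
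of $K$, let $L=L_\alpha$ be the weighted Laplacian of $K$, and let $x_1,x_2,x_3$
be the variables of the edges at $w$. Then $\Phi_H$ is the determinant of the
matrix obtained by adding $x_i$ to the diagonal entry $L_{ii}$ for $i\in T$. By
Proposition \ref{P:dual} we may let the $x_i$ range over $\PP^1$.

Fix $\alpha$, and put
$$\mathcal H=\{y\in\FF^V:(Ly)_u=0\text{ for }u\notin T\},\qquad
D=\{y\in\FF^V:Ly=0,\ y|_T=0\}.$$
Since $L$ is symmetric, $\dim\mathcal H=3+\dim D$. The map
$y\mapsto\big((y_i,(Ly)_i)\big)_{i\in T}$ on $\mathcal H$ has kernel $D$. Its
image $\Lambda$ is isotropic, again by the symmetry of $L$, so $\Lambda$ is
Lagrangian. Let $\ell_i\subset\FF^2$ be the line $\{(s,t):t+x_is=0\}$, or the
line $s=0$ if $x_i=\infty$. The homogenized $\Phi_H$ is nonzero exactly when
$D=0$ and $\Lambda\cap(\ell_1\oplus\ell_2\oplus\ell_3)=0$. Lemma \ref{L:lagr}
now gives
\begin{equation}\label{E:cut}
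U(\Phi_H)\equiv q^2\sum_\alpha\chi(D=0)\,
(2-\varepsilon_1-\varepsilon_2-\varepsilon_3+\varepsilon_2\varepsilon_3)
\pmod{q^3}.
\end{equation}

Let $Y_i$ be the set of $y$ with $Ly=0$, $y_i=1$ and $y_j=0$ for the other two
$j\in T$. The entries of $Ly$ always sum to zero. So $\varepsilon_i=1$ if and
only if $Y_i$ is nonempty, and in that case $Y_i$ is a translate of $D$.
Therefore, modulo $q$,
$$\chi(D=0)\equiv\#D,\qquad\chi(D=0)\,\varepsilon_i\equiv\#Y_i,\qquad
\chi(D=0)\,\varepsilon_2\varepsilon_3\equiv\#(Y_2\times Y_3).$$
For fixed $y$, the $\alpha$ with $L_\alpha y=0$ form a vector space of dimension
at least $(2m-3)-(m-1)\geq1$. Hence $\sum_\alpha\#D$ and $\sum_\alpha\#Y_i$ are
divisible by $q$.

It remains to treat the last term of \eqref{E:cut}. The pairs $(y,z)$ with
$y|_T=(0,1,0)$ and $z|_T=(0,0,1)$ correspond bijectively to the $T$-transversal
spaces $P$ containing $\one$, by $P=\operatorname{span}(\one,y,z)$. The
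Laplacians which kill $y$ and $z$ are the stresses of $P$. By \eqref{E:zero},
$$\sum_\alpha\#(Y_2\times Y_3)=\sum_Pq^{\dim\Str_K(P)}\equiv\kappa_T(\one)
\pmod q.$$
The result follows from \eqref{E:cut} and Proposition \ref{P:dual}.
\end{proof}

The vertex $v$ is represented by an auxiliary line $\FF y\subset P$. The next two
lemmas show what summing over this line does, and which lines contribute.

\begin{lem}\label{L:line}
Let $P\subset\FF^V$ be three-dimensional and let $T$ be a set of three vertices.
The lines $\FF y\subset P$ with $y_i\neq0$ for all $i\in T$ have class congruent
to $\chi(P\text{ is $T$-transversal})$ modulo $q$.
\end{lem}
\begin{proof}
For $S\subset T$, let $P_S$ consist of the elements of $P$ vanishing on $S$. The
class in question is $\sum_S(-1)^{|S|}\,\#\PP(P_S)$. A nonempty projective space
has class congruent to $1$, and $P_S\neq0$ if $|S|\leq2$. So the sum is
congruent to $1-3+3-\chi(P_T\neq0)$.
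\end{proof}

\begin{lem}\label{L:vanish}
If $y\neq0$ vanishes at a vertex $u\notin T_v$, then
$\kappa_{T_w}(y)\equiv0\pmod q$.
\end{lem}
\begin{proof}
A free space $P$ does not vanish at $u$, for otherwise the matrix unit at
$(u,u)$ would be a stress. So $P=P_x$ for a unique plane $\Pi\ni y$ vanishing at
$u$ and a unique $x\in E=\FF^{V\setminus u}/\Pi$. Fix $\Pi$. By \eqref{E:zero},
it suffices to show that $q$ divides the sum of $q^{\dim\Str_K(P_x)}$ over the
$x$ for which $P_x$ is $T_w$-transversal.

Transversality is the nonvanishing of a $3\times3$ determinant. If $u\in T_w$,
this determinant does not depend on $x$, because $\Pi$ vanishes at $u$. The sum
is then empty or runs over all of $E$, and Lemma \ref{L:boundary} applies with
$d=3$ and $c=0$. If $u\notin T_w$, the determinant is a linear form $\lambda$ on
$E$. The sum is the difference of the sums over $E$ and over $\ker\lambda$, and
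Lemma \ref{L:boundary} applies to both with $d=4$ and $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:completion}]
Lemma \ref{L:line} with $T=T_v$ gives
$$I\equiv\sum_{\FF y}\kappa_{T_w}(y)\pmod q,$$
where $\FF y$ runs over the lines in $\FF^V$ with $y_i\neq0$ for all $i\in T_v$.
By Lemma \ref{L:vanish}, only the lines with no zero coordinate contribute. They
form a torus of class $(q-1)^{m-1}$. Multiplication by the diagonal matrix with
entries $y_u$ shows that $\kappa_{T_w}(y)=\kappa_{T_w}(\one)$ for each of them.
Hence $I\equiv(-1)^{m-1}\kappa_{T_w}(\one)\pmod q$, and Proposition \ref{P:cut}
gives
\begin{equation}\label{E:sym}
[X_{G\setminus v}]\equiv(-1)^m\,q^2\,I\pmod{q^3}.
\end{equation}
The right side is unchanged when $v$ and $w$ are exchanged. This proves the
first statement, and counting $\FF_q$-points gives the second.
\end{proof}

\section{The renormalized evaluation of a closed graph}\label{S:closed}

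From now on $\FF=\FF_q$ is a finite field and $\#$ denotes cardinality. Let
$\Gamma$ be a simple graph with vertex set $V$, with $\nu$ vertices and $N$ edges.
Write a coloring as $X_u=(A_u,B_u)$, and regard $A$ and $B$ as $\nu\times3$
matrices. For fixed $A$, the conditions defining $Z(\Gamma)$ are linear in $B$:
$$A_u\cdot B_u=0\quad(u\in V),\qquad
A_u\cdot B_{u'}+A_{u'}\cdot B_u=0\quad(uu'\text{ an edge}).$$
Their solutions form the space $\Mot_\Gamma(A)$ of \emph{motions}. This linear
system is the transpose of the map $M\mapsto MA$ on $\M_\Gamma$. Let $P$ be the
column space of $A$ and let $j=\dim P$. The map $M\mapsto MA$ has rank at most
$j\nu-j(j-1)/2$, so
\begin{equation}\label{E:mot}
\dim\Mot_\Gamma(A)=2\nu-N+\dim\Str_\Gamma(P)\ \geq\ (3-j)\nu+j(j-1)/2.
\end{equation}
For $j=3$ there is a three-dimensional space of \emph{trivial} motions
$B=A\omega$, with $\omega$ alternating. We call $P$ \emph{rigid} if $j=3$ and
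there are no other motions. Let $R(\Gamma)$ be the number of rigid $P$.

\begin{lem}\label{L:ZR}
If $\nu\geq5$, then $Z(\Gamma)\equiv-q^6R(\Gamma)\pmod{q^7}$.
\end{lem}
\begin{proof}
We have $Z(\Gamma)=\sum_Aq^{\dim\Mot_\Gamma(A)}$. By \eqref{E:mot}, each $A$ of
rank at most $1$ contributes a multiple of $q^{2\nu}$. A given plane is the
column space of $(q^3-1)(q^3-q)$ matrices, which together contribute a multiple
of $q^{\nu+2}$. A given three-dimensional space is the column space of
$\#\GL_3(\FF)$ matrices, and $\#\GL_3(\FF)\equiv-q^3\pmod{q^4}$.
\end{proof}

The maps $(A_u,B_u)\mapsto(A_ug,(B_u+A_u\omega)g^{-T})$, with $g\in\GL_3(\FF)$ and
$\omega$ alternating, form a group $\mathcal G$ of isometries of $\VV$, of order
$q^3\,\#\GL_3(\FF)$. For $V_0\subset V$, consider the colorings of $V_0$ by null
vectors whose matrix $A$ has rank $3$. The group $\mathcal G$ acts freely on
them. Let $\mathcal O(V_0)$ be a set of orbit representatives. For
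$X\in\mathcal O(V_0)$, let $\ext_\Gamma(X)$ be the number of colorings counted by
$Z(\Gamma)$ which extend $X$.

\begin{lem}\label{L:gauge}
If $V_0$ contains some vertex together with all its neighbors, then
$$R(\Gamma)\equiv\sum_{X\in\mathcal O(V_0)}\ext_\Gamma(X)\pmod q.$$
\end{lem}
\begin{proof}
The right side equals $\sum_Pq^{\dim\Mot_\Gamma(A)-3}$. Here $P$ runs over the
three-dimensional spaces whose restriction to $V_0$ is injective, and $A$ is any
matrix with column space $P$. So it suffices to show that the remaining $P$ are
not rigid. For such a $P$ there is a nonzero $b\in\FF^3$ with $A_u\cdot b=0$ for
all $u\in V_0$. Let $u_0$ be the vertex in the hypothesis. Putting $B_{u_0}=b$ and
$B_u=0$ elsewhere defines a motion. It is not trivial, because $B$ has rank $1$
while $A\omega$ has even rank.
\end{proof}

\begin{lem}\label{L:low}
If $\nu\geq5$ and $\Gamma$ has a vertex $u$ of degree at most $3$, then
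$R(\Gamma)\equiv0\pmod q$ and $Z(\Gamma)\equiv0\pmod{q^7}$.
\end{lem}
\begin{proof}
Some other vertex is not adjacent to $u$, so Lemma \ref{L:gauge} applies with
$V_0=V\setminus u$. Each $\ext_\Gamma(X)$ is either $0$ or the number of null
vectors in a subspace of $\VV$ of dimension at least $3$. The number of zeros of
a quadratic form in at least three variables is divisible by $q$. The second
statement follows from Lemma \ref{L:ZR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:closed}]
Let $H=G\setminus v$, with $n=\nu-1\geq4$ vertices and $2n-2$ edges. Let $Z^*$ be
defined like $Z(G)$, except that $X_v$ is required to be \emph{non}-orthogonal
to the colors of its four neighbors. By inclusion and exclusion, $Z^*-Z(G)$ is a
signed sum of the numbers $Z(\Gamma)$, where $\Gamma$ is $G$ with at least one
edge at $v$ removed. So $Z(G)\equiv Z^*\pmod{q^7}$ by Lemma \ref{L:low}.

In $Z^*$ the vector $X_v$ is nonzero. There are $q^5+q^3-q^2-1$ nonzero null
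vectors, and by Witt's theorem they are all equivalent under isometries. Take
$X_v=(0,(1,0,0))$. Then $\bil{X_v}{X_u}=y_u$, where $y$ is the first column of
$A$. Thus
$$Z^*=(q^5+q^3-q^2-1)\sum_yZ_y,\qquad
Z_y=\sum_{A}q^{\dim\Mot_H(A)},$$
where $y$ runs over the functions on the vertices of $H$ which are nonzero at
the four neighbors of $v$, and $A$ runs over the matrices with first column $y$.

The matrices of rank $1$ contribute a multiple of $q^{2n}$ to $Z_y$. Each plane
containing $y$ is the column space of $q^4-q^2$ of these matrices, so those of
rank $2$ contribute a multiple of $q^{n+3}$. Each three-dimensional $P\ni y$ is
the column space of $(q^3-q)(q^3-q^2)$ of them, and $\dim\Str_H(P)\geq1$ by
\eqref{E:mot}. Therefore
$$Z_y\equiv q^5\sum_{P\ni y}q^{\dim\Str_H(P)}
\equiv q^6\,\#\{P\ni y:\dim\Str_H(P)=1\}\pmod{q^7}.$$

Suppose that $y_u=0$. Then $u$ has degree $4$ in $H$. By Lemma \ref{L:boundary}
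with $d=4$ and $c=0$, the spaces $P$ which do not vanish at $u$ contribute a
multiple of $q^2$ to $\sum_{P\ni y}q^{\dim\Str_H(P)}$. If $P$ vanishes at $u$,
it has at least two independent stresses supported in the row and column of $u$:
the diagonal entry is arbitrary, and the other four entries satisfy only three
conditions. Hence $Z_y\equiv0\pmod{q^7}$.

There remain $(q-1)^n$ functions $y$ with no zero. For each of them
$Z_y\equiv q^6\rho\pmod{q^7}$, where $\rho=\#\{P\ni\one:\dim\Str_H(P)=1\}$. By
Lemma \ref{L:det}(2) for the Laplacian of $H$, and by Proposition \ref{P:dual},
we have $\rho\equiv-c_2(H)_q\pmod q$. So
$Z(G)\equiv(-1)^nq^6c_2(H)_q\pmod{q^7}$.
\end{proof}

Combining Theorem \ref{T:closed} with Lemma \ref{L:ZR}, we obtain
\begin{equation}\label{E:rigid}
c_2(G\setminus v)_q\equiv(-1)^\nu R(G)\pmod q.
\end{equation}

\section{The twist relation}\label{S:twist}

In this section we prove Theorem \ref{T:twist}. We call $1,2,3,4$ the
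\emph{terminals}, and the other vertices \emph{interior}. An edge is
\emph{terminal} if both of its ends are. For a quadruple $X=(X_1,\dots,X_4)$ of
null vectors, let $\theta(X)$ be the number of extensions of $X$ to a coloring of
$G_1$ by null vectors in which the ends of every terminal edge are
non-orthogonal and the ends of every other edge are orthogonal. This number is
unchanged by similitudes of $\VV$ and by rescaling any $X_j$. We will show that
modulo $q$ it is also unchanged by $\sigma$.

We need the following theorem of Adolphson and Sperber \cite[Theorem 1.2]{AS}.
Let $f$ be a polynomial over $\FF_q$ in which every variable occurs, and let
$\psi$ be a nontrivial additive character. Let $\Delta$ be the convex hull of the
origin and the exponent vectors of $f$. Let $\omega$ be the least $t>0$ such that
$t\Delta$ contains a vector of positive integers. Then
$\operatorname{ord}_q\sum_z\psi(f(z))\geq\omega$.

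\begin{lem}\label{L:AS}
Let $f_1,\dots,f_r$ be nonzero polynomials over $\FF_q$. Suppose that no sum
$\pi_1+\dots+\pi_r$, with $\pi_k$ in the Newton polytope of $f_k$, is a vector of
positive integers. Then $q$ divides the number of common zeros of the $f_k$.
\end{lem}
\begin{proof}
This is clear if some variable does not occur. Otherwise put
$f=\sum_k\alpha_kf_k$, with new variables $\alpha_k$. The number of common zeros is
$q^{-r}\sum\psi(f)$. If a vector of positive integers lies in $t\Delta$, then $t$
is at least the sum of its $\alpha$-coordinates. By hypothesis these coordinates
cannot all be $1$. So $\omega\geq r+1$.
\end{proof}

A \emph{grading} of $\VV$ is a decomposition $\VV=\bigoplus_{k\in\ZZ}\VV_k$ such
that the map $\lambda(s)$ which multiplies $\VV_k$ by $s^k$ preserves $Q$, for an
indeterminate $s$. The weights of a homogeneous basis then sum to zero.

\begin{lem}\label{L:degen}
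Fix a grading and integers $t_1,\dots,t_4$ with $\sum_jd_jt_j=0$. Suppose that
$X_j\in\bigoplus_{k\geq t_j}\VV_k$ is null, and let $X_j^\circ$ be its component
in $\VV_{t_j}$. Then $\theta(X)\equiv\theta(X^\circ)\pmod q$.
\end{lem}
\begin{proof}
The vector $X_j(s)=s^{-t_j}\lambda(s)X_j$ is null, is polynomial in $s$, and has
$X_j(0)=X_j^\circ$. For $s\neq0$ we have $\theta(X(s))=\theta(X)$. So it suffices
to show that $q$ divides $\sum_{s\in\FF}\theta(X(s))$.

For $g\in\FF$ we have $\chi(g\neq0)\equiv\#\{z:zg=0\}\pmod q$. Hence, modulo $q$,
this sum counts the solutions of the following system. The unknowns are $s$, a
vector $X_u$ for each interior vertex $u$ of $G_1$, written in a homogeneous basis,
and a scalar $z_e$ for each terminal edge $e$ of $G_1$. The equations are:
\begin{itemize}
\item $Q(X_u)=0$ for each interior vertex $u$;
\item $\bil{X_u}{X_{u'}}=0$ for each edge $uu'$ between interior vertices;
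\item $\bil{X_u}{X_j(s)}=0$ for each edge from an interior vertex $u$ to a
terminal $j$;
\item $z_e\bil{X_i(s)}{X_j(s)}=0$ for each terminal edge $e=ij$.
\end{itemize}
Discard the equations which vanish identically, and suppose that a sum $\pi$ as
in Lemma \ref{L:AS} is a vector of positive integers. Every $z_e$ must occur. The
six coordinates of $\pi$ belonging to $X_u$ sum to at most $2+4$. So no equation
was discarded, and these six coordinates are all $1$.

Give each coordinate of $X_u$ the weight of its basis vector, give $s$ weight $1$,
and give $z_e$ weight $0$. The four kinds of equations are homogeneous, of weights
$0$, $0$, $-t_j$ and $-t_i-t_j$. So $\pi$ has weight $-\sum_jd_jt_j=0$. But the
coordinates of each $X_u$ contribute zero in total, so the weight of $\pi$ equals
its $s$-coordinate, which is positive. This contradiction shows that Lemma
\ref{L:AS} applies.
\end{proof}

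\begin{prop}\label{P:theta}
We have $\theta(X_1,X_2,X_3,X_4)\equiv\theta(X_2,X_1,X_4,X_3)\pmod q$.
\end{prop}
\begin{proof}
Put $g_{ij}=\bil{X_i}{X_j}$. The proof has three steps.

\emph{Step 1: modulo $q$, the number $\theta(X)$ depends only on the $g_{ij}$.}
Let $W$ be the span of the $X_j$. Let $W_0$ be the subspace of null vectors in
$W\cap W^\perp$, and let $W_1$ be a complement of $W_0$ in $W$. Choose a subspace
$W_0'\subset W_1^\perp$ which is paired perfectly with $W_0$. After modifying its
basis by elements of $W_0$, we may assume that $Q$ vanishes on it. Grade $\VV$ by
$\VV_1=W_0$, $\VV_{-1}=W_0'$ and $\VV_0=(W_0\oplus W_0')^\perp$. Lemma
\ref{L:degen} with all $t_j=0$ lets us replace the $X_j$ by their projections to
$W_1$, which have the same $g_{ij}$. The linear relations among these projections
are the null vectors in the radical of the quadratic form
$\sum_{i<j}g_{ij}z_iz_j$ on $\FF^4$, so they are determined by the $g_{ij}$. By
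Witt's extension theorem, which holds in every characteristic since the polar form
of $\VV$ is nondegenerate, the projected quadruple is determined by the $g_{ij}$ up
to an isometry of $\VV$.

\emph{Step 2: if $g_{13}=0$, then $g_{24}$ may be replaced by $0$.}
Let $a_1,a_2,a_3$ and $b_1,b_2,b_3$ be the standard bases of the two summands of
$\VV$. By Step 1 we may take
$$X_1=a_1,\quad X_3=a_2,\quad X_2=g_{12}b_1+g_{23}b_2+a_3,\quad
X_4=g_{14}b_1+g_{34}b_2+g_{24}b_3.$$
Give $a_1,a_2,b_3$ weight $1$ and $b_1,b_2,a_3$ weight $-1$. Put $t_1=t_3=1$ and
$t_2=t_4=-1$. Then $\sum_jd_jt_j=0$, and Lemma \ref{L:degen} removes the term
$g_{24}b_3$. The same argument applies with the indices $1,2$ or the indices $3,4$
exchanged. So we may assume that each of the pairs $\{g_{13},g_{24}\}$ and
$\{g_{14},g_{23}\}$ consists of two zeros or of two nonzero elements. This
reduction commutes with $\sigma$.

\emph{Step 3: rescaling.}
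Put $h_{ij}=g_{ij}$ if $g_{ij}\neq0$, and $h_{ij}=1$ otherwise. Multiply
$X_1,X_2,X_3,X_4$ by
$$h_{23}h_{24},\qquad h_{13}h_{14},\qquad h_{14}h_{24},\qquad h_{13}h_{23},$$
respectively. Then apply the similitude $(A,B)\mapsto(\mu A,B)$ with
$\mu=(h_{13}h_{14}h_{23}h_{24})^{-1}$. This fixes $g_{12}$ and $g_{34}$, exchanges
$g_{13}$ with $g_{24}$, and exchanges $g_{14}$ with $g_{23}$. These are the products
of the quadruple $(X_2,X_1,X_4,X_3)$, so Step 1 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:twist}]
Suppose first that $G_2$ has no interior vertex, and let $n_{ij}$ be the number of
its edges joining $i$ and $j$. The vertices $1,2$ have equal degrees in $G_2$, and
so do $3,4$. This forces $n_{13}=n_{24}$ and $n_{14}=n_{23}$. So $\sigma$ preserves
$G_2$ and $G'\cong G$, and the result follows from Theorem \ref{T:closed}.

Otherwise let $V_0$ be the vertex set of $G_2$, and let $\tau$ be the number of
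terminal edges of $G_1$. Lemma \ref{L:gauge} applies to $G$, and to every graph
obtained from $G$ by removing some of these $\tau$ edges. If at least one edge is
removed, the resulting sum is divisible by $q$, by Lemma \ref{L:low}. Inclusion and
exclusion therefore give
$$R(G)\equiv(-1)^\tau\sum_X\theta(X_1,X_2,X_3,X_4)\pmod q,$$
where $X$ runs over the elements of $\mathcal O(V_0)$ which are orthogonal along the
edges of $G_2$. The same formula holds for $R(G')$, with $\theta(X_2,X_1,X_4,X_3)$
in place of $\theta(X_1,X_2,X_3,X_4)$. So $R(G)\equiv R(G')\pmod q$ by Proposition
\ref{P:theta}, and the theorem follows from \eqref{E:rigid}.
\end{proof}

\section{Some examples}

We check formulas \eqref{E:sym} and \eqref{E:rigid} on the two smallest graphs.
Their decompletions are the wheels with three and four spokes, which are known to
have $c_2=-1$ \cite{BS}.

Let $G=K_5$. Then $K$ is a triangle and $m=3$. The only three-dimensional space is
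$\FF^3$, so $I=1$ and \eqref{E:sym} gives $c_2=-1$. On the closed graph every point
of $\Gr(3,5)$ is rigid. So $R(G)\equiv1$, and \eqref{E:rigid} also gives $c_2=-1$.

Let $G$ be the octahedron. Then $K$ consists of two triangles with a common edge,
$m=4$, and $\Gr(3,4)=\PP^3$. A space is free exactly when the Pl\"ucker coordinates
of the two triangles are nonzero. The triples $T_v$ and $T_w$ give the other two
Pl\"ucker coordinates. Hence $I=(q-1)^3$, and \eqref{E:sym} gives $c_2=-1$.

For the closed octahedron, the motions modulo trivial ones correspond to the
quadratic forms $g_1z_1z_1'+g_2z_2z_2'+g_3z_3z_3'$ which vanish on $P^\perp$. Here
$z_i,z_i'$ are the coordinates at opposite vertices. Modulo $q$, such a form
vanishes on $2$ three-dimensional subspaces of $\FF^6$ if it has rank $6$, and on
$1$ if it has rank $4$ or $2$. The number of non-rigid $P$ is therefore congruent to
$2(q-1)^2+3(q-1)+3\equiv2$. So $R(G)\equiv1-2$, and \eqref{E:rigid} again gives
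$c_2=-1$.

\end{document}
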